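\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\Ha}{\mathcal H^{n-1}}
\newcommand{\KKn}{\mathcal K^n}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\bar{\mathbb E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{\bf How close to a constant must the $L_p$ curvature be for uniqueness?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
B\"or\"oczky and Saroglou showed that for $p\in[0,1)$, the $L_p$ Minkowski problem has exactly one solution, and this solution is positive, once the density $g$ is close enough to $1$ in a H\"older norm. We determine how close is close enough. Given $\theta<1$, for all large $n$ and all $p\in[-\theta n,1)$, the same conclusion holds for every measurable $g$ with
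$$\|g-1\|_\infty\le c(\theta)\,\frac{1-p}{n}\sqrt{\min\Big\{n,\log\frac{3n}{1-p}\Big\}},$$
and this bound is optimal up to the constant, simultaneously in $n$ and $p$. In particular, for $p=-n/2$ the admissible perturbation does not shrink with the dimension. No symmetry is assumed. A main step is a dimension free stability estimate for the spectrum of the Hilbert--Brunn--Minkowski operator under $L^\infty$ perturbations of the $L_p$ curvature.
\end{abstract}

\section{Introduction}

By a convex body we mean a compact convex subset of $\R^n$ that has interior points. The convex bodies containing the origin $o$ form the class $\KKn_o$, and those containing it in their interior form the class $\KKn_{(o)}$. We denote the Euclidean unit ball by $B^n$, and the support function and the surface area measure of $K$ by $h_K$ and $S_K$ (see Schneider \cite{Sch14} for background). Given $p<1$ and a density $g$ on $\Sn$, Lutwak's $L_p$ Minkowski problem \cite{Lut93} is to find $K\in\KKn_o$ with
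\begin{equation}\label{main}
h_K^{1-p}\,dS_K=g\,d\Ha .
\end{equation}
For a smooth positive $h=h_K|_{\Sn}$, this reads $h^{1-p}\det(\nabla^2h+h\,{\rm Id})=g$. If $o\in\partial K$, then \eqref{main} places no restriction on $S_K$ on the set $\{h_K=0\}$.

When $g\equiv1$ and $-n<p<1$, the ball is the only smooth solution, by Brendle, Choi, Daskalopoulos \cite{BCD17}. For nearly constant $g$, uniqueness was obtained among symmetric bodies by Chen, Huang, Li, Liu \cite{CHLL20}, and for $n=3$, $p=0$ by Chen, Feng, Liu \cite{CFL22}. Our starting point is the next theorem.

\begin{theorem}[B\"or\"oczky, Saroglou \cite{BS24}]\label{BS}
Let $n\ge2$, $\alpha\in(0,1)$ and $p\in[0,1)$. If $\|g-1\|_{C^\alpha}$ is smaller than a positive constant depending on $n,\alpha,p$, then \eqref{main} has exactly one solution in $\KKn_o$, and its support function is positive and $C^{2,\alpha}$.
\end{theorem}

Hu, Ivaki \cite{HI25} found another proof for $p=0$, based on a stability estimate. B\"or\"oczky, Chen, Liu, Saroglou \cite{BCLS} extended Theorem~\ref{BS} to $p\in(-1,0)$, and asked about $-n<p\le-1$. These proofs end with the inverse function theorem, and give no value for the constant. We also mention that Liu, Sun, Xiong \cite{LSX}, building on \cite{OAI}, settle uniqueness for $p\ge0$ among bodies whose centroid is the origin. The solutions considered here need not have this property.

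Let $\eta(n,p)$ be the supremum of all $\eta\in[0,1]$ such that for every measurable $g$ with $\|g-1\|_\infty<\eta$, equation \eqref{main} has exactly one solution in $\KKn_o$, and this solution lies in $\KKn_{(o)}$. Set
$$
\Theta(n,p)=\frac{1-p}{n}\sqrt{\min\Big\{n,\log\frac{3n}{1-p}\Big\}} .
$$

\begin{theorem}\label{lower}
For every $\theta\in(0,1)$, there exist $c(\theta)>0$ and $n_0(\theta)$ with the following property. If $n\ge n_0(\theta)$, $-\theta n\le p<1$, and $g$ is measurable with
$$\|g-1\|_\infty\le c(\theta)\,\Theta(n,p),$$
then \eqref{main} has exactly one solution $K\in\KKn_o$. It satisfies $\frac12\le h_K\le2$ on $\Sn$, and $h_K$ is $C^{2,\alpha}$ on $\Sn$ if $g$ is $C^\alpha$.
\end{theorem}

The size of this neighbourhood cannot be improved.

\begin{theorem}\label{upper}
There exist absolute constants $c,C,n_0>0$ such that the following hold for $n\ge n_0$.
\begin{description}
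\item{(i)} If $0<1-p\le cn$, then for some smooth $g>0$ with $\|g-1\|_\infty\le C\,\Theta(n,p)$, equation \eqref{main} has a solution with $o\in\partial K$. If also $1-p\ge e^{-cn}$, then the same equation has a second solution, which lies in $\KKn_{(o)}$.
\item{(ii)} If $0<n+p\le cn$, then for some smooth $g>0$ with $\|g-1\|_\infty\le C\,\frac{n+p}n$, equation \eqref{main} has at least two solutions.
\end{description}
\end{theorem}

Outside the ranges (i) and (ii), the quantity $\frac{n+p}{n}\Theta(n,p)$ is bounded below, while $\eta\le1$. Hence $\eta(n,p)\le C\frac{n+p}n\Theta(n,p)$ for all $p\in(-n,1)$ and $n\geq n_0$, and
$$
c(\theta)\,\Theta(n,p)\le\eta(n,p)\le C\,\Theta(n,p)\qquad\mbox{for }-\theta n\le p<1,\ n\ge n_0(\theta).
$$
Thus $\eta(n,p)$ has order $1$ if $-p$ is a fixed fraction of $n$, order $(1-p)\sqrt{\log n}/n$ if $n^{-1}\le 1-p\le\sqrt n$, and order $(1-p)/\sqrt n$ if $1-p\le e^{-n}$. The optimality refers to the $L^\infty$ norm. Theorem~\ref{lower} says nothing about small dimensions or about $n+p=o(n)$, and by Theorem~\ref{upper} (ii), $c(\theta)$ has to tend to zero as $\theta\to1$. We were not able to decide the following.

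\begin{problem}
Is $\eta(n,p)\ge c\,\frac{n+p}{n}\,\Theta(n,p)$ for all $p\in(-n,1)$, with an absolute constant $c>0$?
\end{problem}

Our argument starts from an inequality of Ivaki, Milman \cite{IM23}, which was first applied to non-constant densities by Hu, Ivaki \cite{HI25}. We use it in each direction separately, and for non-smooth bodies; this is prepared in Section~\ref{secAux}. In Section~\ref{secOrigin}, we show that every solution has the origin deep in its interior, and this is where $\Theta$ appears. Section~\ref{secGap} shows that the first eigenvalue of the Hilbert--Brunn--Minkowski operator above $n-1$ stays near $2n$, although no pointwise bound on the principal curvatures is available. Theorem~\ref{lower} then follows by the method of continuity. Theorem~\ref{upper} is the subject of Section~\ref{secUpper}.

\section{Notation and two lemmas on the gradient of the support function}\label{secAux}

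Let $\sigma$ be the uniform probability measure on $\Sn$. We write $\nabla,\Delta$ for the spherical gradient and Laplacian, $D$ for the Euclidean derivative, $x_e=\langle x,e\rangle$ for a unit vector $e$, and
$$q=1-p,\qquad J=\min\{n,\log(3n/q)\},\qquad \Theta=q\sqrt J/n .$$
For $K\in\KKn_o$, let $h=h_K$, $S=S_K/\Ha(\Sn)$ and $v=v(K)=V(K)/V(B^n)=\int h\,dS$. So \eqref{main} becomes $h^q\,dS=g\,d\sigma$. For almost every $u\in\Sn$, the point $X(u)=Dh(u)=h(u)u+\nabla h(u)$ is the only boundary point with normal $u$, and the Alexandrov second derivative $h_{ee}=\langle D^2h\,e,e\rangle$ exists. We denote by $\bar P=hS/v$ the normalized cone-volume measure, and by $\bE$ the expectation with respect to it.

We use $\|u_e\|_{L^k(\sigma)}\le C\sqrt{k/n}$ and $\sigma(u_e\ge s)\le e^{-ns^2/2}$ freely. If $o\in K$ and $\bar h=\int h\,d\sigma$, then $K\subset C\sqrt n\,\bar hB^n$, so L\'evy's concentration inequality and H\"older's inequality give
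\begin{equation}\label{khin}
c\,\bar h^{\,s}\le\int h^s\,d\sigma\le C\,\bar h^{\,s}\qquad\mbox{for }0\le s\le6 .
\end{equation}
By Mueller, Weissler \cite{MW82},
\begin{equation}\label{lsi}
\Ent_\sigma(F^2)\le\frac2{n-1}\int|\nabla F|^2d\sigma,\qquad
\|e^{s\Delta}F\|_{L^k(\sigma)}\le\|F\|_{L^{l}(\sigma)}\ \mbox{ if }\ k-1=e^{2(n-1)s}(l-1).
\end{equation}

Two theorems on a log-concave random vector $x$ in $\R^d$, with mean $\bar x$ and covariance matrix $\Sigma$, will be needed. By Paouris' inequality \cite{Pao06,ALLOPT},
\begin{equation}\label{paouris}
\big({\rm E}|x-\bar x|^k\big)^{1/k}\le C\big(\sqrt{\tr\Sigma}+k\sqrt{\|\Sigma\|}\big)\qquad\mbox{for }k\ge1 .
\end{equation}
By the slicing theorem of Klartag, Lehec \cite{KL25}, the density of $x$ is at most $C^d(\det\Sigma)^{-1/2}$. All these constants are absolute.

Suppose that $\bar P$ is absolutely continuous. A uniform point $x$ of $K$ is distributed as $T^{1/n}X(u)$, where $u$ has law $\bar P$, and $T$ is independent of $u$ and uniform on $[0,1]$. Therefore $\bE\Psi(X)=\frac{n+k}n{\rm E}\Psi(x)$ for $k$-homogeneous $\Psi$, and the covariance matrix $\Sigma$ of $x$ satisfies
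\begin{equation}\label{Sigma}
\tfrac n{n+2}\Cov_{\bar P}X\le\Sigma\le\Cov_{\bar P}X+n^{-2}\,\bE X\otimes\bE X .
\end{equation}

\begin{lemma}\label{parts}
Let $K\in\KKn_o$ with $h>0$ almost everywhere, and let $e\in\Sn$. If $h^{s-1}\in L^1(\sigma)$ and $i\ge0$ is an integer, then
\begin{equation}\label{ibp1}
\int\big(s\,h^{s-1}X_eu_e^i+i\,h^su_e^{i-1}\big)\,d\sigma=(n-1+s+i)\int h^su_e^{i+1}\,d\sigma .
\end{equation}
If $h^p\in L^1(\sigma)$ and $a\in\R$, then
\begin{equation}\label{ibp2}
\int h^{1+p}h_{ee}\,d\sigma\le\int h^p(X_e-a)\big((n+p)hu_e-(1+p)X_e\big)\,d\sigma .
\end{equation}
\end{lemma}
\begin{proof}
We may assume that $h>0$; otherwise use $K+\delta B^n$ and let $\delta\to0$, by dominated convergence and Fatou's lemma. A $k$-homogeneous function $\Psi$ satisfies $\int\partial_e\Psi\,d\sigma=(n-1+k)\int\Psi u_e\,d\sigma$. For \eqref{ibp1}, take $\Psi(y)=h(y)^sy_e^i$. For \eqref{ibp2}, take the $BV$ function $\Psi=h^{1+p}(X_e-a)$, and discard the singular part of $\partial_eX_e$, which is a non-negative measure.
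\end{proof}

For smooth bodies, and summed over an orthonormal basis, the next statement is \cite[Lemma~3.2]{IM23}.

\begin{lemma}\label{BL}
If $K\in\KKn_o$ and $\bar P$ is absolutely continuous, then $(n-1)\Var_{\bar P}X_e\le\bE[h\,h_{ee}]$ for $e\in\Sn$.
\end{lemma}
\begin{proof}
Let $\psi=\frac12\|\cdot\|_K^2$, which may take the value $\infty$; its Legendre transform is $\frac12h^2$. A random vector $Y$ with density proportional to $e^{-\psi}$ is distributed as $RX(u)$, where $u$ has law $\bar P$, and $R\ge0$ is independent of $u$ with ${\rm E}R^2=n$. The law of $D\psi(Y)=Ru/h(u)$ is absolutely continuous. So almost surely $\psi$ and $\frac12h^2$ are twice differentiable at the corresponding points, and
$$(D^2\psi(Y))^{-1}=hD^2h+X\otimes X\quad\mbox{at }u .$$
The Brascamp--Lieb inequality \cite{BL76}, $\Var F(Y)\le{\rm E}\langle(D^2\psi)^{-1}DF,DF\rangle$, holds with the Alexandrov Hessian. Indeed, apply it on a compact convex subset of ${\rm int}\{\psi<\infty\}$ to a mollification of $\psi+\delta|\cdot|^2$, remove the mollification by bounded convergence, let $\delta\to0$, and exhaust the domain. Take $F(y)=y_e-a\|y\|_K$ with $a=\bE X_e$. Then $F(Y)=R(X_e-a)$ and $DF(Y)=e-au/h$. As $D^2h\,u=0$ and $\langle X,u\rangle=h$, we obtain $n\Var_{\bar P}X_e\le\bE[h\,h_{ee}]+\Var_{\bar P}X_e$.
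\end{proof}

\section{The position of the origin in a solution}\label{secOrigin}

In this section and the next, we fix $\theta\in(0,1)$ and $A\ge1$. The positive constants $c,C$ depend only on $\theta$ and $A$, and may change from line to line. We write $a\approx b$ for $c\le a/b\le C$, and $o(1)$ for a quantity that tends to zero as $n\to\infty$ at a rate depending only on $\theta$ and $A$. We assume that $n$ is large, that $g$ is measurable, and that
\begin{equation}\label{standing}
-\theta n\le p<1,\qquad\|g-1\|_\infty\le\eps\le c,\qquad\gamma:=\frac{\eps^2n(1+q)}{q^2}\le A .
\end{equation}
Note that $n+p\approx n$ and $\eps^2\le\gamma$. If $\eps=a\Theta$, then $\gamma=a^2(1+q)J/n\le4a^2$.

Let $K\in\KKn_o$ solve \eqref{main}. Then $\Omega=\{h=0\}$ is $\sigma$-null, and $h^{-q}\in L^1(\sigma)$. We introduce the probability measure
$$dP=Z^{-1}h^p\,d\sigma,\qquad Z=\int h^p\,d\sigma .$$
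The symbols $\E$, $\Var$, $\Cov$ and $\|\cdot\|_k$ refer to $P$. The density of $\bar P$ with respect to $P$ lies in $[1-3\eps,1+3\eps]$. We set
$$\xi=\E X\in K,\qquad t(u)=\langle\xi,u\rangle,\qquad h_0=h-t,\qquad W_e=\Var X_e,\qquad\alpha_e=\Cov(hu_e,X_e).$$
For the rest of this section, we dilate $K$ so that $\E h^2=1$. This multiplies $g$ in \eqref{main} by a constant, and changes neither $P$ nor $\bar P$. Lemma~\ref{parts} gives
\begin{equation}\label{basic}
\E[hu]=\frac{1+p}{n+p}\,\xi,\qquad \E[h\,h_{ee}]\le(n+p)\alpha_e-(1+p)W_e .
\end{equation}

\begin{lemma}\label{cov}
\begin{description}
\item{(i)} $W_e\le C/n$ and $\E[h^2u_e^2]\le C/n+C(q|\xi|/n)^2$ for $e\in\Sn$.
\item{(ii)} There is a subspace $L$ of dimension $d\ge q+cn$ such that $W_e\ge c/n$ for $e\in L\cap\Sn$.
\item{(iii)} $Z\ge c^n$, and $Z\approx1$ if $p>0$.
\end{description}
\end{lemma}
\begin{proof}
Lemma~\ref{BL} and \eqref{basic} yield $(n+p-C\eps n)W_e\le(n+p)\alpha_e$. With $U_e=\Var(hu_e)$, this and the Cauchy--Schwarz inequality show that
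\begin{equation}\label{WaU}
W_e\le(1+C\eps)\alpha_e,\qquad\alpha_e\le(1+C\eps)U_e .
\end{equation}
Below, sums over $e$ run through an orthonormal basis, so $\sum W_e=\E h_0^2+\E|\nabla h_0|^2$ and $\sum\alpha_e=\E[hh_0]$.

\medskip\noindent{\bf Case 1.} $p<-2$.
By \eqref{ibp1} with $s=2+p$, $i=1$, and by \eqref{basic},
$$
(n+2+p)U_e+|2+p|\,\alpha_e=1+\frac{(1+p)(n-2-p)}{(n+p)^2}\,\xi_e^2\le1 .
$$
Together with \eqref{WaU}, this gives $U_e\le C/n$ and $\alpha_e,W_e\le(1+C\eps)/n$. Now (i) follows from \eqref{basic}. Moreover,
$$1+\frac{|1+p|}{n+p}|\xi|^2=\E[hh_0]=\sum\alpha_e\le1+C\eps .$$
So $|\xi|^2\le Cn/q$, and $\sum W_e\ge\E h_0^2\ge(\E[hh_0])^2\ge1$. Thus at most $C\eps n$ eigenvalues of $\Cov X$ are below $1/(2n)$, proving (ii).

For (iii), note that $\E|X|^2\le Cn/q$, and hence $\E h^3\le\E|X|^3\le C(n/q)^{3/2}$ by \eqref{paouris}. We apply \eqref{lsi} to $F=Z^{-1/2}h^{1+p/2}$, which has $\int F^2d\sigma=1$, and use Jensen's inequality:
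$$-\log Z\le\frac{Cq^2}{n}\,\E|X|^2+|2+p|\,\E[h^2\log h]\le Cq+q\log\E h^3\le Cn .$$

\noindent{\bf Case 2.} $-2\le p<1$.
Since $Z=\int h^{2+p}d\sigma$, \eqref{khin} and the Cauchy--Schwarz inequality give $\E[h^2u_e^2]\le C/n$, and (i) follows from \eqref{WaU}. We have $Z\approx\bar h^{2+p}$. Also $Z\ge\bar h^p$ if $p\le0$, and $Z\approx\bar h^p$ if $p>0$. This proves (iii), and that $\bar h\approx1$ if $p>0$. As $q\le3$, (ii) will follow from (i) once we show that $\E h_0^2\ge c$.

If $p\le0$, then $\bar h^2=(\int h_0\,d\sigma)^2\le\int h^ph_0^2\,d\sigma\int h^{|p|}d\sigma$, and \eqref{khin} gives the claim.

Let $0<p<1$, and suppose that $\delta=\E h_0^2$ is small. Then $\E t^2\ge\frac14$, so $|\xi|\approx\sqrt n$. The barycenter of $S$ is $o$, and $t\le0$ on $\Omega$; therefore $\int th^{-q}g\,d\sigma\ge0$. For $F=(h^{-q}-1)/q$, this means that
\begin{equation}\label{tF}
\int tFg\,d\sigma\ge-\frac1q\int t(g-1)\,d\sigma\ge-\frac{C\eps}q\ge-1 .
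\end{equation}
Since $t\le h$ and $-\log h\le F\le h^{-1}-1$, we have $tF\le1+|t|h$ almost everywhere. There is a constant $c_1>0$ with $\sigma(t\le-c_1)\ge c$. On this set $h_0\ge c_1$, so the integral of $h^p$ over it is at most $C\delta$. Hence $h\le C\delta$, and $tF\le c_1\log(C\delta)$, on a set of measure at least $c$. This contradicts \eqref{tF} unless $\delta\ge c$.
\end{proof}

The next proof adapts the classical volume estimate for sections of solutions of the Monge--Amp\`ere equation (cf.\ Caffarelli \cite{Caf90}). The subspace $L$ is needed because $K$ might still be very thin in some directions.

\begin{lemma}\label{negative}
$\|1/h\|_j\le C$ for $1\le j\le cn$.
\end{lemma}
\begin{proof}
It suffices to prove that $P(h\le s)\le C^ns^{cn}$ for $0<s\le c$. Let $Q=\{y\in B^n:h(y)\le s\}$ and $a(s)=v(Q)\ge\sigma(h\le s)$. Averaging over $y_0\in Q$, we find $y_0$ such that the symmetric body $M=(Q-y_0)\cap(y_0-Q)\subset B^n$ has $v(M)\ge2^{-n}a(s)$. Let $E\subset\Sn$ be the radial projection of $y_0+\frac12M$, and let $\varrho(u)\le1$ be the largest norm of a point of $y_0+\frac12M$ in direction $u\in E$. Then
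\begin{equation}\label{Ebig}
h\le s/\varrho\ \mbox{ on }E,\qquad\int_E\varrho^n\,d\sigma\ge4^{-n}a(s).
\end{equation}
As $0\le h\le s$ on $y_0+M$, convexity gives $|\langle X(u),y\rangle|\le2s$ for $y\in M$ and almost all $u\in E$. So the projection $X(u)|L$ lies in $Y=2s(M\cap L)^*$, where the polar is taken in $L$. Among the sections of $M$ parallel to $L$, the central one is the largest, whence $V(M)\le\mathcal H^d(M\cap L)\,\mathcal H^{n-d}(B^{n-d})$. The Blaschke--Santal\'o inequality now gives $\mathcal H^d(Y)\le C^nn^{-d/2}s^d/a(s)$.

By \eqref{Sigma}, Lemma~\ref{cov} (ii) and the slicing theorem, the projection to $L$ of a uniform point of $K$ has density at most $(C\sqrt n)^d$. The cone from $o$ over $X(E)$ projects into $Y$. Therefore
\begin{equation}\label{Esmall}
P(E)\le2\bar P(E)\le C^ns^d/a(s).
\end{equation}

If $p\le0$, then $P(E)\ge4^{-n}s^pa(s)/Z$ by \eqref{Ebig}, so $a(s)^2\le C^nZs^{d-p}$. Using Lemma~\ref{cov} (iii),
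$$P(s/2<h\le s)\le2^ns^pa(s)/Z\le C^ns^{(d+p)/2}.$$
As $d+p\ge cn$, summing over dyadic values of $s$ gives the claim.

If $p>0$, then $4^{-n}a(s)\le\sigma(E)\le a(s^2)+Cs^{-2}P(E)$, and \eqref{Esmall} implies that $a(s)\le C^n\big(a(s^2)+s^{d/2-1}\big)$. We iterate this. The remainder $C^{in}a(s^{2^i})$ tends to zero as $i\to\infty$, because $a(s)\le s^q\int h^{-q}d\sigma$. So $a(s)\le C^ns^{d/2-1}$ for $s\le c$, and $P(h\le s)\le Ca(s)$.
\end{proof}

We shall measure the position of the origin from the point
$$z=\frac{\E[h^{-2}X]}{\E h^{-2}}\in{\rm int}\,K,\qquad\mbox{and we set}\qquad r=\min_{\Sn}h_{K-z},\qquad m=\frac1v\int_\Omega h_{K-z}\,dS .$$
By Lemmas~\ref{cov} (i) and \ref{negative}, $\E h^{-2}\approx1$ and
\begin{equation}\label{zxi}
|z-\xi|\le C\sqrt{\Var(h^{-2})/n}\le C/\sqrt n .
\end{equation}

\begin{lemma}\label{balance}
We have $|z|\le C\eps\sqrt n/q$ and $m\le C\eps^2/q$. In addition, $\big\||X|\big\|_{\sqrt n}\le C$, and $\|u_e\|_{2j}\le C\sqrt{j/n}$ for $e\in\Sn$ and integers $1\le j\le\max\{2,cJ\}$.
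\end{lemma}
\begin{proof}
Formula \eqref{ibp1} with $s=-q$, $i=0$ reads
\begin{equation}\label{zid}
(n+p-2)\,\E[u/h]=-q\,\E[h^{-2}]\,z .
\end{equation}
Since $\int u\,dS=o$, and $dS/v=d\bar P/h$ off $\Omega$, we have $m=\bE[\langle z,u\rangle/h]$. We replace $\bar P$ by $P$, and estimate the error by Lemmas~\ref{cov} (i) and \ref{negative} and by \eqref{zxi}:
$$m+\frac{cq}n|z|^2\le3\eps\,\E\frac{|\langle z,u\rangle|}h\le C\eps|z|\Big(\frac1{\sqrt n}+\frac qn|z|\Big).$$
This proves the first two claims. In particular,
\begin{equation}\label{xi}
|\xi|\le C\Big(\frac{\eps\sqrt n}q+\frac1{\sqrt n}\Big)\le C,\qquad(1+q)|\xi|\le C\sqrt n .
\end{equation}
So $\|\Sigma\|\le C/n$ by \eqref{Sigma}. Now \eqref{paouris} gives $\||X|\|_{\sqrt n}\le C$, and, in dimension one, $\|X_e\|_k\le C(|\xi|+k/\sqrt n)$.

Let $b=\|u_e\|_{2j}$. By \eqref{ibp1} with $s=p$, $i=2j-1$, H\"older's inequality and Lemma~\ref{negative},
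$$cn\,b^2\le2j+|p|\,b\,\|X_e/h\|_{2j}\le2j+C(1+q)\,b\,(|\xi|+j/\sqrt n).$$
The last claim follows from \eqref{xi} and $(1+q)\sqrt j\le Cn$.
\end{proof}

\begin{proposition}\label{origin}
If $\eps=a\Theta$ with $a\le c$, then $r\ge c\sqrt{J/n}$ and $|z|\le Ca\,r$. In particular, $o\in{\rm int}\,K$.
\end{proposition}
\begin{proof}
Lemma~\ref{balance} gives $|z|\le Ca\sqrt{J/n}$ and $nm\le Ca^2qJ/n$, so only the bound on $r$ needs proof. Choose an integer $j\approx J$ with $2\le j\le\max\{2,cJ\}$, where $c\le\frac12$. As $J\le\log(3n/q)$, we have $e^jnm\le Ca^2$.

Let $\nu\in\Sn$ satisfy $h_{K-z}(\nu)=r$. Consider the function $\chi(x)=\exp\big(\frac jr\langle x-z,\nu\rangle-j\big)$, which is at most $1$ on $K$. Let $\pi_K$ be its mean over $K$, and let $\pi=\bE\chi(X)$. Jensen's inequality for the probability measure proportional to $h^{-2}P$ gives $\E[h^{-2}\chi(X)^{1/2}]\ge ce^{-j/2}$, and hence $\pi\ge ce^{-j}$. By H\"older's inequality and Lemmas~\ref{negative} and \ref{balance}, every unit vector $\nu'$ satisfies
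\begin{equation}\label{holder}
\bE\big[\chi(X)|u_{\nu'}|/h\big]\le C\sqrt{j/n}\;\pi^{1-1/j}\le C\sqrt{j/n}\;\pi .
\end{equation}
We apply the divergence theorem in $K$ twice. The field $\chi(x)(x-z)$ has divergence at most $2n\chi$. Since $h=h_{K-z}+\langle z,u\rangle$, \eqref{holder} gives $\pi\le2\pi_K+C|z|\sqrt{j/n}\,\pi$, and so $\pi\le4\pi_K$. The field $\chi(x)\nu$ has divergence $j\chi/r$, and $S(\Omega)/v\le m/r$. Thus
$$\frac j{nr}\cdot\frac\pi4\le\frac{j}{nr}\,\pi_K\le C\sqrt{j/n}\;\pi+\frac mr .$$
It follows that $j/4\le Cr\sqrt{jn}+Ca^2$, and therefore $r\ge c\sqrt{j/n}$.
\end{proof}

\section{A dimension free spectral gap and the proof of Theorem~\ref{lower}}\label{secGap}

In addition to \eqref{standing}, we now assume that $g$ is smooth and that $K\in\KKn_{(o)}$ solves \eqref{main}. We no longer dilate $K$. By Caffarelli's regularity theory \cite{Caf90}, $h$ is smooth, and $\tau=\nabla^2h+h\,{\rm Id}$ is positive definite.

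The estimates of Section~\ref{secOrigin} remain valid, because $\ell=(\E h^2)^{1/2}\approx1$. To see this, note that the quantities associated with $K/\ell$ satisfy $\ell^{p-n}\approx v/Z$. Here $v\le C^n$ since $\bE|X|^2\le C$, and $v\ge(\bE[1/h])^{-n}\ge c^n$ by the isoperimetric inequality. Also $c^n\le Z\le C^n$, by Lemma~\ref{cov} (iii) and, for $p\le0$, by $1/Z=\E h^{|p|}\ge(\E[1/h])^{-|p|}$.

Set
$$w=h_0-1,\qquad\mathcal D=\E|\nabla w|^2+\frac{1+q}n|\xi|^2,\qquad\beta=\gamma^{1/4}+n^{-1/2}.$$
We have $\tr\tau\ge n-1+\log\det\tau\ge n-1-2\eps-q(w+t)$, or equivalently,
\begin{equation}\label{subsol}
\Delta w+(n-1+q)w\ge-2\eps-qt .
\end{equation}

\begin{lemma}\label{L1}
We have $\mathcal D\le C\beta^2/n$, $\E|w|\le C\beta/n$ and $v\ge e^{-C\beta}$. Furthermore,
\begin{equation}\label{conseq}
|\xi|\le\frac{C\beta}{\sqrt{1+q}},\quad\|h^{\pm2}-1\|_2=o(1),\quad|z-\xi|=\frac{o(1)}{\sqrt n},\quad d_{TV}(P,\sigma)\le C\beta\sqrt{\frac{1+q}n}+o(1).
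\end{equation}
\end{lemma}
\begin{proof}
By Lemmas~\ref{negative} and \ref{balance}, we have $c\le h\le|X|\le C$ outside a set of $P$-measure at most $e^{-\sqrt n}$. This set contributes at most $n^{-5}$ to $\E(1+|X|+1/h)^4$. We use this below whenever a power of $h$ or $|X|$ is replaced by a constant. We also use $\E|t|\le C|\xi|/\sqrt n$.

Let $R=h\tr\tau/(n-1)-|X-\xi|^2$. Summing Lemma~\ref{BL} over a basis gives $\bE R\ge-|\bE X-\xi|^2\ge-C\eps^2/n$. As $\bE R\le(1+3\eps)\E R+6\eps\,\E R_-$, we get
$$-\E R\le6\eps\,\E R_-+C\eps^2/n .$$
On the other hand, \eqref{basic} gives
$$-\frac{n-1}{n+p}\,\E R\ge\sum_e(W_e-\alpha_e)=\E|\nabla w|^2+\E t^2-\frac{1+p}{n+p}|\xi|^2\ge c\mathcal D-\frac{C\beta^2}n .$$
In the last step, the term with $|\xi|^2$ is at least $c\frac{1+q}n|\xi|^2$ if $p<-2$, while $|\xi|^2\le C\beta^2$ by \eqref{xi} if $p\ge-2$. The lower bound for $\tr\tau$ shows that $R_-\le|\nabla w|^2+C(1+|X|)(|w|+|t|+\eps/n)$, and $\eps\,\E|t|\le C\beta^2/n$ by \eqref{xi}. As $\eps\le c$, we conclude that
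\begin{equation}\label{D1}
\mathcal D\le C\eps\,\E|w|+C\beta^2/n .
\end{equation}

Next, multiply \eqref{subsol} by $\chi=\min\{1,w_-/a\}$, where $a>0$, and integrate by parts against $P$:
$$(n-1)\E[\chi w_-]\le\frac{\E|\nabla w|^2}a+|p|\,\E\frac{|\nabla h||\nabla w|}h+2\eps+q\,\E|t|
\le\frac{\mathcal D}a+C\big(n\mathcal D+\sqrt{n\mathcal D}+\eps+n^{-4}\big).$$
Since $w_-\le a+\chi w_-$, optimizing in $a$ gives $\E w_-\le C\big(\mathcal D+\sqrt{\mathcal D/n}+\beta^2/n\big)$.

For $w_+$, we use $\bE[h_0/h]=1$, the isoperimetric inequality $\bE[1/h]\ge v^{-1/n}$, and Jensen's inequality applied to $\bE h^{-p}\le(1+\eps)/v$. These yield
\begin{equation}\label{iso}
\bE[w/h]=1-\bE[1/h]\le\frac{\log v}n\le\frac{\eps+p\,\bE\log h}n .
\end{equation}
If $p\le0$, then $p\,\bE\log h\le|p|(\bE[1/h]-1)=-|p|\,\bE[w/h]$, so $\bE[w/h]\le\eps/n$. If $p>0$, then $p\,\bE\log h\le C(\E|w|+\sqrt{\mathcal D})$. In both cases, the bound on $\E w_-$ leads to
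$$\E|w|\le C\big(\mathcal D+\sqrt{\mathcal D/n}+\beta^2/n\big).$$
With \eqref{D1}, this proves the estimates for $\mathcal D$ and $\E|w|$, and then \eqref{iso} gives $\log v\ge-C\beta$.

The first bound in \eqref{conseq} is contained in the one for $\mathcal D$. The second follows from $\E|h-1|\le C/\sqrt n$, and the third from \eqref{zxi}. Finally, by \eqref{lsi}, the entropy of $h^2P/\E h^2$ relative to $\sigma$ is at most $C\frac{(1+q)^2}n\E|\nabla h|^2\le C(1+q)\mathcal D$, and Pinsker's inequality gives the last bound.
\end{proof}

From now on, all integrals and norms in this section are taken with respect to $\sigma$, unless indicated otherwise.

\begin{lemma}\label{hyper}
Let $\kappa\in(0,\frac12)$, $b>0$ and $e\in\Sn$. Suppose that a Lipschitz function $\phi\ge0$ satisfies
$$\Delta\phi+(2-\kappa)(n-1)\phi\ge-b\,(1+\sqrt n|u_e|)$$
in the weak sense, and that $\sigma(\phi>b/n)\le10^{-4}$. Then $\|\phi\|_k\le Ck^{1-\kappa/2}\,b/n$ for $k\ge2$.
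\end{lemma}
\begin{proof}
Let $\lambda=(2-\kappa)(n-1)$, $F=b(1+\sqrt n|u_e|)$ and $e^{2(n-1)s}=k-1$. Then
$$\phi\le e^{\lambda s}e^{s\Delta}\phi+\int_0^se^{\lambda s'}e^{s'\Delta}F\,ds'.$$
By \eqref{lsi}, $\|e^{s\Delta}\phi\|_k\le\|\phi\|_2$, and $\|e^{s'\Delta}F\|_k\le Cb\sqrt k\,e^{-(n-1)s'}$ for $s'\le s$. So $\|\phi\|_k\le k^{1-\kappa/2}(\|\phi\|_2+Cb/n)$. Since $\|\phi\|_2\le b/n+\frac1{10}\|\phi\|_4$, the case $k=4$ gives $\|\phi\|_2\le Cb/n$.
\end{proof}

\begin{proposition}\label{tails}
There is a constant $c_*>0$ such that the following hold.
\begin{description}
\item{(i)} If $\beta^2(1+q)\le cn$, then $\|w_+\|_k\le Ck^{1-c}\beta/n$ for $k\ge2$, and $\max w\le o(1)$.
\item{(ii)} If $\beta\le c$ and $|\xi|\le c_*\min h_0$, then $\max|w|=o(1)$ and $\int\exp(n|\nabla w|^2/\beta)\,d\sigma\le C$.
\end{description}
\end{proposition}
\begin{proof}
Write $\xi=|\xi|e$, and note that $q|\xi|\le C\beta\sqrt n$ by \eqref{conseq}.

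(i) By Lemma~\ref{L1}, $\sigma(w>C\beta/n)\le10^{-4}$. In view of \eqref{subsol} and Kato's inequality, Lemma~\ref{hyper} applies to $w_+$ with $\kappa=(1-\theta)/3$ and $b=C\beta$. For the maximum, let $w(u_0)\ge s$ with $s\in(0,1]$. Then $h_0(u)\ge(1+s)\langle u,u_1\rangle$ for a unit vector $u_1$ and all $u$ with $\langle u,u_1\rangle\ge0$. So $w\ge s/2$ on a cap of measure at least $(cs)^{n/2}$, and $cs^{3/2}\le\|w_+\|_n\le Cn^{-c}$.

(ii) Let $\varrho\le h_0$ be the radial function of $K-\xi$, and let $N=1/\varrho$ be the support function of its polar body. If $u$ is the normal at $\varrho(\omega)\omega$, then $DN(\omega)=u/h_0(u)$, and the curvatures of the two bodies are related by
$$\det(\nabla^2N+N\,{\rm Id})(\omega)\cdot\det\tau(u)=(|DN|/N)^{n+1}.$$
We have $h(u)=(1+\langle\xi,DN\rangle)/|DN|$ and $|\xi||DN|\le c_*$. With $\phi=N-1$ and $y=|\nabla N|/N$, the argument for \eqref{subsol} gives
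$$\Delta\phi+(n-1+q)\phi\ge-2\eps+\frac{n+p}2\log(1+y^2)-2q\,|\langle\xi,DN\rangle| .$$
Where $y\ge1$, the right hand side is at least $-2\eps$, provided that $c_*$ is small. Where $y\le1$ and $\phi>0$, we use $|\langle\xi,DN\rangle|\le|\xi|N(|\omega_e|+y)$ and $|\xi|\phi\le c_*$ to bound it from below by
$$-2\eps-2q|\xi|N|\omega_e|-C(q|\xi|N)^2/n\ge-C\beta(1+\sqrt n|\omega_e|)-C\sqrt n\,\phi .$$
Moreover, $\int\varrho^n=v\ge1-C\beta$, while $\int(\varrho^n-1)_+\le\int nw_+e^{nw_+}\le C\beta$ by (i). So $\int(1-\varrho^n)_+\le C\beta$, which gives $\sigma(\phi>C\beta/n)\le10^{-4}$. Thus Lemma~\ref{hyper} applies to $\phi_+$, and $\max\phi\le o(1)$ as in (i). Since $w_-\le\phi_+$, we get $\max|w|=o(1)$ and $\|w\|_k\le Ck^{1-c}\beta/n$. In particular,
\begin{equation}\label{expw}
\int\exp(12n|w|/\beta)\,d\sigma\le C .
\end{equation}

Let $\omega(u)$ be the direction of $X(u)-\xi$. Then
$$|\nabla w(u)|^2=\varrho(\omega(u))^2-h_0(u)^2\le3|w(\omega(u))|+3|w(u)| .$$
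The map $\omega$ pushes $h_0S=h_0h^{-q}g\,\sigma$ forward to $\varrho^n\sigma$, and $\int h^q\le\int e^{q(w+t)}\le C$. By the Cauchy--Schwarz inequality, $\int\Psi(\omega(u))\,d\sigma\le C(\int\Psi^2\varrho^n)^{1/2}$ for $\Psi\ge0$. We take $\Psi=\exp(6n|w|/\beta)$; the right hand side is bounded because $\|w\|_k\le Ck^{1-c}\beta/n$. One more use of the Cauchy--Schwarz inequality, together with \eqref{expw}, completes the proof.
\end{proof}

The Hilbert--Brunn--Minkowski operator of $K$ (see Kolesnikov, Milman \cite{KM22}, where it is divided by $n-1$) is
$$\mathcal L\phi=h\tr(\tau^{-1}\nabla^2\phi)+2\tau^{-1}(\nabla h,\nabla\phi).$$
It is elliptic and self-adjoint in $L^2(hS)$, with Dirichlet form $\int h^2\tau^{-1}(\nabla\phi,\nabla\phi)\,dS$. The functions $1$ and $u_e/h$ are eigenfunctions of $-\mathcal L$, with eigenvalues $0$ and $n-1$. The derivative of $\log(h^q\det\tau)$ in the direction $h\phi$ is $\mathcal L\phi+(n-p)\phi$.

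\begin{proposition}\label{gap}
If $\beta\le c$ and $|\xi|\le c_*\min h_0$, then $\frac12\le h\le2$, and every eigenvalue of $-\mathcal L$ other than $0$ and $n-1$ is at least $2n\big(1-C\sqrt\beta-o(1)\big)$. In particular, $n-p$ has distance at least $\min\{q,1\}$ from the spectrum of $-\mathcal L$.
\end{proposition}
\begin{proof}
By Proposition~\ref{tails} and \eqref{conseq}, $|h-1|\le C\beta+o(1)$. By the min-max principle, it suffices to bound the Rayleigh quotient of $\phi$ when $F=h^{p/2}\phi$ is orthogonal in $L^2(\sigma)$ to $1,u_1,\dots,u_n$. We take $\int F^2=1$, so that $\int\phi^2h\,dS\le1+\eps$.

Let $-\Delta\Psi=F$ and $Y=\nabla\Psi$. Then $\int|Y|^2\le\frac1{2n}$, and $\int|\nabla Y|^2\le1$ by Bochner's formula. The entropy inequality, Proposition~\ref{tails} (ii) and \eqref{lsi} give
$$\frac n\beta\int|\nabla w|^2|Y|^2\le\Ent_\sigma(|Y|^2)+C\int|Y|^2\le\frac Cn .$$
The point of testing with $Y$ is that $\tau$, unlike $\tau^{-1}$, depends linearly on $h$. So we can integrate by parts:
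$$\int\tau(Y,Y)=\int h_0|Y|^2-\int\langle\nabla w,\,Y\,{\rm div}\,Y+\nabla_YY\rangle\le\frac{1+C\sqrt\beta+o(1)}{2n}.$$
Also, since $|\nabla h|\le|\nabla w|+|\xi|$,
$$\int h^{p/2}\langle\nabla\phi,Y\rangle=1-\frac p2\int\frac Fh\langle\nabla h,Y\rangle\ge1-C|p|\Big(\frac{\sqrt\beta}n+\frac{|\xi|}{\sqrt n}\Big)\ge1-C\sqrt\beta .$$
The square of the left hand side is at most $\int h^p\tau^{-1}(\nabla\phi,\nabla\phi)\cdot\int\tau(Y,Y)$, and $h^2\,dS=gh\cdot h^p\,d\sigma$. This proves the eigenvalue bound. The last claim holds because $n-1+q=n-p\le(1+\theta)n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Let $A=1$ and $\eps=a\Theta$, where $a=a(\theta)$ is small. Then \eqref{standing} holds and $\beta\le c$. By Proposition~\ref{origin}, every solution for a measurable $g$ with $\|g-1\|_\infty\le\eps$ lies in $\KKn_{(o)}$. If $g$ is smooth, then Proposition~\ref{origin} and $|z-\xi|=o(1)/\sqrt n$ give $|\xi|\le c_*\min h_0$. So Proposition~\ref{gap} applies to every solution.

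We use the method of continuity, as in \cite{CHLL20}. Let $g_s=(1-s)g_0+sg_1$, where $g_0,g_1$ are smooth and within $\eps$ of $1$. The solutions for $s\in[0,1]$ satisfy $\frac12\le h\le2$, so they form a compact set in $C^{2,1/2}$ by \cite{Caf90}. At each of them the linearized operator is invertible. Hence they form finitely many disjoint differentiable arcs, each parametrized by $s\in[0,1]$. Taking $g_0\equiv1$ and using \cite{BCD17}, we see that each such smooth density has exactly one solution. Along an arc, $(\mathcal L+n-p)(\dot h/h)=(g_1-g_0)/g_s$. By Proposition~\ref{gap}, the solutions $K_0,K_1$ therefore satisfy
\begin{equation}\label{lip}
\|h_{K_0}-h_{K_1}\|_2\le C(n,p)\,\|g_0-g_1\|_2 .
\end{equation}

Now let $g$ be measurable with $\|g-1\|_\infty\le\eps/2$. Mollifying $g$ and using the Blaschke selection theorem, we obtain a solution with $\frac12\le h\le2$. Let $K$ be any solution. As $h_K>0$, we have $dS=f\,d\sigma$ with $f=gh_K^{-q}$. Let $f_i$ be the convolutions of $f$ with a smooth zonal approximate identity. Then $\int uf_i\,d\sigma=o$, and the solutions $K_i$ of the classical Minkowski problem for $f_i$ are smooth and, suitably translated, tend to $K$. The smooth functions $g_i=h_{K_i}^qf_i$ tend to $g$ in $L^2$. By the uniform continuity of $\log h_K$, they satisfy $\|g_i-1\|_\infty\le\eps$ for large $i$. Doing this for two solutions and applying \eqref{lip}, we find that the two coincide. The $C^{2,\alpha}$ regularity follows from \cite{Caf90}.
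\end{proof}

\section{Additional solutions and the proof of Theorem~\ref{upper}}\label{secUpper}

We compare a positive solution with a minimizer of the functional of Chou, Wang \cite{ChW06}. Non-uniqueness was derived from the existence of a non-extremal solution already in \cite{JLW15,Mil,BS24}. Let $G(s)=s^p/p$, or $G(s)=\log s$ if $p=0$, and set
$$\Phi(K,y)=\int G(h_{K-y})\,g\,d\sigma,\qquad\Phi(K)=\sup_{y\in K}\Phi(K,y).$$
The following lemma is essentially contained in \cite{ChW06,BBCY19}. We include a proof, because we need the extremal property as well as the equation.

\begin{lemma}\label{minimizer}
Let $-n<p<1$, and let $g$ lie between two positive constants. Then \eqref{main} has a solution $K\in\KKn_o$ that minimizes $\Phi$ among convex bodies of its volume, and satisfies $\Phi(K)=\Phi(K,o)$.
\end{lemma}
\begin{proof}
Consider bodies with $v(K)=1$ and centroid $o$. Each satisfies $h_K\ge\frac{{\rm diam}\,K}{n+1}|u_e|$ for some $e\in\Sn$. So as ${\rm diam}\,K\to\infty$, we have $\Phi(K)\to\infty$ if $p\ge0$. If $p<0$, then $\Phi<0$, and $\Phi(K)\to0$, because the Blaschke--Santal\'o inequality $\int h_K^{-n}d\sigma\le1$ makes $h_K^p$ uniformly integrable. By concavity in $y$, the supremum defining $\Phi$ may be taken over ${\rm int}\,K$, so $\Phi$ is lower semicontinuous. Hence a minimizer $K$ exists.

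The function $\Phi(K,\cdot)$ is upper semicontinuous, and strictly concave where it is finite. We translate $K$ so that its unique maximum point is $o$. Then $\sigma(h=0)=0$. This is clear for $p\le0$. For $p>0$ it follows from $\Phi(K,sy)\ge(1-s)^p\Phi(K,o)+c(y)s^p\sigma(h=0)$, where $y\in{\rm int}\,K$ and $s\to0^+$.

Let $\phi$ be continuous with compact support in $\{h>0\}$, and let $K_s$ be the Wulff shape of $h+s\phi$. For small $|s|$, the bodies $K_s$ and $K$ agree in a fixed neighbourhood of $o$. The maximum point $y_s$ of $\Phi(K_s,\cdot)$ tends to $o$, by upper semicontinuity and the uniqueness of the maximum point. So $y_s\in K$, and
$$\Phi(K_s)\le\int G(h_{K-y_s}+s\phi)\,g\,d\sigma\le\Phi(K)+s\int\phi h^{-q}g\,d\sigma+o(s).$$
By Alexandrov's lemma, $v(K_s)=1+ns\int\phi\,dS+o(s)$. Dilating $K_s$ to volume $V(B^n)$ and using minimality for both signs of $s$, we get $\int\phi h^{-q}g\,d\sigma=\int h^pg\,d\sigma\cdot\int\phi\,dS$. Thus a dilate of $K$ solves \eqref{main}.
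\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper} (i)]
Let $g=1+\eps\tanh(\sqrt n\,u_1)$ with $\eps=a\Theta$, where the absolute constant $a\geq 1$ will be chosen shortly. We use Section~\ref{secGap} with $\theta=\frac12$ and $A=4a^2$. If $q/n$ and $1/n$ are small in terms of $a$, then \eqref{standing} and the assumption of Proposition~\ref{tails} (i) hold. Let $K$ be the solution from Lemma~\ref{minimizer}, and suppose that $o\in{\rm int}\,K$.

Then $\E[u_1g/h]=0$, and \eqref{zid} gives
$$z_1=\frac{(n+p-2)\,\eps}{q\,\E h^{-2}}\;\E\frac{u_1\tanh(\sqrt n\,u_1)}h .$$
By \eqref{conseq}, we may assume that $\E h^{-2}\le2$ and $P(|u_1|\ge n^{-1/2},\,h\le2)\ge\frac1{10}$, and we deduce that $|\xi|\ge c_0a\sqrt{J/n}$, where $c_0\in(0,1)$ does not depend on $a$. We fix $a=9/c_0$. Since $o\in K$, Proposition~\ref{tails} (i) gives $|\xi|\le\max h_0\le\frac32$. Hence $J<n$, so that $J=\log(3n/q)$.

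Let $e=\xi/|\xi|$ and $K'=\{x\in K:x_e\ge n^{-1/2}\}$. Seen from $\xi$, the points of $K\setminus K'$ lie in directions $\omega$ with $\omega_e\le-|\xi|/3$. By Proposition~\ref{tails} (i),
$$v(K)-v(K')\le\Big(\int h_0^{2n}d\sigma\Big)^{1/2}e^{-n|\xi|^2/36}\le Ce^{-2J}\le C(q/n)^2 .$$
As $v(K)\approx1$, we have $v(\lambda K')=v(K)$ for some $\lambda\ge1$ with $\log\lambda\le Cq^2/n^3$.

On the other hand, let $y\in K$ with $|y|=n^{-1/2}$. By Proposition~\ref{tails} (i) and \eqref{xi}, there is a set of $\sigma$-measure at least $c$ on which $|\langle y,u\rangle|\ge1/n$ and $(1+q)(w_++|t|+|\langle y,u\rangle|)\le C$. On this set, $G''\le-cq$ between $h$ and $h_{K-y}$. Since $\int uh^{-q}g\,d\sigma=o$, Taylor's formula gives $\Phi(K,y)\le\Phi(K)-cq/n^2$. By concavity, the same holds for all $y\in K$ with $|y|\ge n^{-1/2}$. Hence $\Phi(K')\le\Phi(K)-cq/n^2$. Using the homogeneity of $\Phi$ and $\int h^pg\,d\sigma=v(K)\le C$, we arrive at
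$$\Phi(\lambda K')\le\Phi(K)-\frac{cq}{n^2}+\frac{Cq^2}{n^3}<\Phi(K)$$
when $q/n$ is small. This contradicts minimality, so $o\in\partial K$.

Finally, let $e^{-cn}\le q\le cn$ with $c$ small. Then $\gamma=a^2(1+q)J/n$, and with it $\beta$, is as small as we please. Follow the branch of smooth positive solutions for $1+s(g-1)$ that starts from $B^n$ at $s=0$. As long as $|\xi|\le c_*\min h_0$, Proposition~\ref{tails} (ii) and \eqref{conseq} give $\min h_0\ge\frac12$ and $|\xi|\le C\beta\le c_*/4$. So this condition persists along the branch, and by Proposition~\ref{gap} the branch reaches $s=1$. It ends at a solution in $\KKn_{(o)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper} (ii)]
Fix an even smooth $\chi$ supported in $[-2,2]$ with $\chi''=1$ on $[-1,1]$. For small $b,\eps>0$, let $h(u)=H(u_1)$, where $H(s)=1+\frac{\eps b^2}n\chi(\sqrt n\,s/b)$. At $s=u_1$, the eigenvalues of $\nabla^2h+h\,{\rm Id}$ are $H-sH'=1+O(\eps b^2/n)$, with multiplicity $n-2$, and $(1-s^2)H''+H-sH'$. So $h$ is the support function of a symmetric body $K$ with $v(K)=1+O(\eps b^2)$. This body solves \eqref{main} for
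$$g=1+\eps\chi''(\sqrt n\,u_1/b)+O(\eps b^2).$$

Let $T={\rm diag}(\lambda,\lambda^{-1/(n-1)},\dots,\lambda^{-1/(n-1)})$. If $\lambda$ is large in terms of $b$, then $T^{-1}u/|T^{-1}u|$ lies in the strip $|u_1|\le b/\sqrt n$ outside a set of $\sigma$-measure at most $b^2$. A linear change of variables gives
$$\int h_{TB^n}^p\,g\,d\sigma=\int g\Big(\frac{T^{-1}u}{|T^{-1}u|}\Big)|T^{-1}u|^{-n-p}\,d\sigma\ge\lambda^{-\frac{n+p}{n-1}}\big(1+\eps-C\eps b^2\big).$$
We fix $b$ small, then $\lambda$, and take $\eps=C'(n+p)/n$ with a large absolute constant $C'$; this is small if $n+p\le cn$. Then the right hand side exceeds $1+\eps/2>v(K)^{1-p/n}$. As $g$ is even, $\Phi(M)=\frac1p\int h_M^pg\,d\sigma$ for symmetric $M$, and in particular $\Phi(K)=v(K)/p$. Since $p<0$, we obtain $\Phi\big(v(K)^{1/n}TB^n\big)<\Phi(K)$. Therefore the solution provided by Lemma~\ref{minimizer} is different from $K$.
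\end{proof}

\end{document}
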